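\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defe}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\pf}[1]{\par\noindent\textbf{Proof of #1:}\\}
\newcommand{\fin}{\hfill$\blacksquare$\par\medskip}
\def\C{\mathbb{C}}\def\R{\mathbb{R}}
\def\g{\mathfrak{g}}\def\k{\mathfrak{k}}\def\uu{\mathfrak{u}}
\def\A{\mathcal{A}}\def\AA{\mathfrak{A}}\def\G{\mathcal{G}}\def\M{\mathcal{M}}
\def\D{\mathcal{D}}\def\HH{\mathcal{H}}\def\SS{\mathcal{S}}\def\CC{\mathcal{C}}
\def\OC{\mathcal{O}^{\C}}\def\E{\mathsf{E}}
\def\ad{\operatorname{ad}}\def\Ad{\operatorname{Ad}}\def\tr{\operatorname{tr}}
\def\SL{\mathrm{SL}}

\begin{document}
\title{Hyperk\"ahler structures on the complex coadjoint orbits of the Virasoro algebra, of loop groups and of $W$-algebras}
\author{Claude}
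\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every complex coadjoint orbit of the Virasoro algebra with non-zero central charge carries a hyperk\"ahler metric, defined on the whole orbit, whose complex symplectic form is the Kirillov-Kostant-Souriau form. The same holds for the affine coadjoint orbits of complex loop groups and for the symplectic leaves of the classical affine $W$-algebras, for arbitrary monodromy in type $A$ and for semi-simple monodromy in all types. When the monodromy is semi-simple, the orbit is dense in a complete strong hyperk\"ahler Hilbert manifold. For loop groups, the metric is invariant under the compact real form and extends the K\"ahler metric of the real orbit. On the complexification of $\mathrm{Diff}(S^1)/\mathrm{PSL}_2(\R)$, it equals the Weil-Petersson metric at the base point.
\begin{center}\textbf{R\'esum\'e}\end{center}
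Nous montrons que toute orbite coadjointe complexe de l'alg\`ebre de Virasoro, de charge centrale non nulle, est hyperk\"ahl\'erienne. Il en va de m\^eme pour les groupes de lacets et les $W$-alg\`ebres, en type $A$ ou lorsque la monodromie est semi-simple. Dans ce dernier cas, l'orbite est dense dans une vari\'et\'e hilbertienne hyperk\"ahl\'erienne compl\`ete.
\end{abstract}

\tableofcontents

\section{Introduction}

A theorem of P.~B.~Kronheimer \cite{Kro}, completed by O.~Biquard \cite{Biq} and A.~G.~Kovalev \cite{Kov}, asserts that the coadjoint orbits of a complex semi-simple Lie group carry hyperk\"ahler metrics whose complex symplectic form is the Kirillov-Kostant-Souriau (KKS) form. The metrics come from Nahm's equations on a half-line. By allowing a pole at the origin, R.~Bielawski \cite{Bie} obtained the same conclusion for the intersections of orbits with Slodowy slices.

For Hermitian-symmetric orbits, O.~Biquard and P.~Gauduchon \cite{BG} found a closed formula. A.~B.~Tumpach \cite{Tum} carried this case to infinite dimension, by constructing hyperk\"ahler structures on the complexified Hermitian-symmetric affine coadjoint orbits of $L^*$-groups. The main example there is the restricted Grassmannian, which owes much of its importance to two other families of affine coadjoint orbits, those of loop groups and those of $\mathrm{Diff}(S^1)$ (see \cite{PS}, \cite{KW}). These are out of reach of the methods of \cite{Tum}. The bracket of a loop algebra is unbounded for the invariant scalar product, and the Virasoro algebra has neither an invariant scalar product nor a complex group.

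The closest earlier result is due to S.~K.~Donaldson \cite{Don1}. He used Hitchin's equations on a disc to obtain a hyperk\"ahler metric on the space of based loops in a complex group, which is the loop group orbit with trivial monodromy. On the Virasoro side, the finite-dimensional model is the hyperk\"ahler metric on a neighborhood of Teichm\"uller space in its complexification (\cite{Don2}, a case of \cite{Fei} and \cite{Kal}; see also \cite{EMRST}), which is not complete. To our knowledge, no hyperk\"ahler metric had been constructed on a whole complex Virasoro orbit.

Our main result, Theorem~\ref{main}, provides such a metric on every complex Virasoro orbit of non-zero central charge. It treats at the same time the orbits of loop groups and the symplectic leaves of the $W$-algebra of an arbitrary nilpotent element. The monodromy is arbitrary for $\SL_r(\C)$, and satisfies the condition of Definition~\ref{pol} for the other groups. That condition holds for all semi-simple monodromies, and in that case the orbit is dense in a \emph{complete strong} hyperk\"ahler Hilbert manifold. For loop groups, Theorem~\ref{real} gives the same invariance and the same restriction to the real orbit as in \cite{Tum}. For the Virasoro algebra we prove invariance under rotations only. This parallels Bielawski's metrics, which retain only a centralizer as symmetry group.

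We use Hitchin's equations \cite{Hit} on a half-cylinder, with a pole along the boundary circle. At the infinite end, the boundary condition is that of tame harmonic bundles (\cite{Sim}, \cite{Kon}). The idea that a Nahm pole encodes an oper appears, in dimension three, in the work of D.~Gaiotto and E.~Witten \cite{GW}. Harmonic maps with this kind of behavior at the boundary were studied by P.~Li and L.-F.~Tam \cite{LT}. Our Hilbert completion is modeled on the Weil-Petersson theory of L.~Takhtajan and L.-P.~Teo \cite{TT}. The moduli space being infinite-dimensional, compactness arguments are not available. They are replaced by a differential inequality of the kind used by O.~A.~Ladyzhenskaya \cite{Lad} for planar Navier-Stokes flows, which gives both completeness and the existence of solutions.

Section~\ref{prel} describes the orbits and the function spaces. Section~\ref{moduli} constructs the complete hyperk\"ahler manifold $\M$ (Theorem~\ref{hk}), and section~\ref{flat} identifies it with a space of flat connections (Theorem~\ref{kh}). The metric is transferred to the orbits in section~\ref{orbit} and restricted to the real orbits in section~\ref{restr}. The linear estimates are proved in the Appendix.

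\section{Preliminaries}\label{prel}

By a hyperk\"ahler structure we mean a smooth Riemannian metric with smooth orthogonal almost complex structures $I_1$, $I_2$, $I_3=I_1I_2$ whose forms $\omega_j=\langle I_j\cdot,\cdot\rangle$ are closed. It is \emph{strong} if the metric defines the topology of the tangent spaces. The $I_j$ are then parallel, by Lemma~6.8 in \cite{Hit}.

Let $G\subset\SL_r(\C)$ be a connected, simply connected complex simple group stable under $x\mapsto x^*$. Let $K=G\cap\mathrm{U}(r)$, and let $\g$, $\k$ be the Lie algebras. The prefix $L$ denotes smooth maps defined on $S^1=\R/2\pi\mathbb{Z}$. An element $B\in L\g$ stands for the connection $\partial_\theta+B$. The affine coadjoint action of $LG$ is
$$k\cdot B=kBk^{-1}-k'k^{-1},$$
and we set $\nabla_B\xi=\xi'+[B,\xi]$. If $\Phi_B'=-B\Phi_B$ and $\Phi_B(0)=1$, the \emph{monodromy} of $B$ is $\Phi_B(2\pi)$. The loops $k$ with $k\cdot B=\tilde B$ are exactly the maps
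\begin{equation}\label{floquet}
k=\Phi_{\tilde B}\,k_0\,\Phi_B^{-1},
\end{equation}
where $k_0\in G$ conjugates the monodromy of $B$ to that of $\tilde B$.

Fix an $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\g$, possibly zero, with $e^*=f$ and $h^*=h$. Every nilpotent orbit contains such an $f$. Let $\g_m$ be the eigenspace of $\ad h$ of \emph{weight} $m$, let $N=\exp\g_{>0}$, and let $\g^e\subset\g_{\geq0}$ be the centralizer of $e$. Then $\g=\g^e\oplus[f,\g]$, and $\ad f$ is injective on $\g_{>0}$. The Drinfeld-Sokolov slice is $\SS=f+L\g^e$. We recall its standard properties \cite{DS}.

\begin{lem}\label{ds}
(i) For $B\in\SS$ one has $L\g=L\g^e+\nabla_BL\g$. If $\zeta\in L\g_{>0}$ and $\nabla_B\zeta\in L\g^e$, then $\zeta=0$.

(ii) Each element of $f+L\g_{\geq-1}$ equals $n\cdot B$ for a unique pair $(n,B)\in LN\times\SS$, which depends smoothly on it.
\end{lem}

\pf{Lemma \ref{ds}}
Let $\zeta$ have weight $m$. Up to terms of weight greater than $m-2$, one has $\nabla_B\zeta=[f,\zeta]$. If $m>0$, then in the same sense $\exp\zeta$ changes an element of $f+L\g_{\geq-1}$ by $-[f,\zeta]$. The components in $[f,\g]$ can therefore be removed one weight at a time, starting with the lowest. The uniqueness statements follow by looking at the component of lowest weight of $\zeta$ or of $\log n$.\fin

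For a conjugacy class $\CC\subset G$, the \emph{complex orbit} is
$$\OC=\{B\in\SS~|~\Phi_B(2\pi)\in\CC\}.$$
By Lemma~\ref{ds}(i), the monodromy is transverse to $\CC$ on $\SS$. Apply the implicit function theorem to continuous loops, with a finite-dimensional complement made of smooth loops. It shows that $\OC$ is a complex Fr\'echet submanifold of $\SS$, with tangent space $L\g^e\cap\nabla_BL\g$ at $B$. Its KKS form is
\begin{equation}\label{kks}
\Omega(\nabla_B\xi,\nabla_B\eta)=\int_{S^1}\tr(\xi\,\nabla_B\eta)\,d\theta.
\end{equation}
The components of the sets $\OC$ are the symplectic leaves of the classical affine $W$-algebra of $(\g,f)$. For $f=0$, the $\OC$ are the affine coadjoint orbits of $LG$. For $G=\SL_2(\C)$ and the standard triple, $B=f+qe$ corresponds to the Hill operator $\partial_\theta^2-q$. Solving $\nabla_B\xi\in L\g^e$ in terms of the lower left entry $v$ of $\xi$ gives
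\begin{equation}\label{vir}
\nabla_B\xi=(\delta_vq)\,e,\qquad \delta_vq=q'v+2qv'-\tfrac12v''',\qquad \Omega(\delta_vq,\delta_wq)=\int_{S^1}v\,\delta_wq\,d\theta.
\end{equation}
This is the coadjoint action of the complex Virasoro algebra, whose orbits are thus the components of the $\OC$ (see \cite{KW}). Changing the non-zero central charge multiplies $\Omega$ by a constant. This is absorbed by scaling the metric and rotating $(I_2,I_3)$.

\begin{defe}\label{pol}{\rm
Let $\Lambda,\beta\in\g$ commute, with $[\Lambda,\Lambda^*]=0$ and $\beta^*=\beta$. Let $P$ be the parabolic subgroup defined by the non-negative eigenvalues of $\ad\beta$, and $U=\exp\uu$ its unipotent radical. The pair $(\Lambda,\beta)$ \emph{polarizes} $\CC$ if $\CC_0=\CC\cap e^{-2\pi\Lambda}U$ is non-empty and open in $e^{-2\pi\Lambda}U$, and if every element of $G$ conjugating a point of $\CC_0$ into $\CC_0$ lies in $P$.}
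\end{defe}

\begin{lem}\label{all}
Every semi-simple class is polarized by a pair $(\Lambda,0)$. Every class of $\SL_r(\C)$ is polarized by some pair.
\end{lem}

\pf{Lemma \ref{all}}
A semi-simple class meets the complexification of a maximal torus of $K$, which gives the first assertion. Let $x\in\SL_r(\C)$ have minimal polynomial $\prod_i(X-\lambda_i)$, with repeated factors, and set $F_j(x)=\ker\prod_{i\leq j}(x-\lambda_i)$. After conjugation, $F_\bullet(x)$ is a standard flag. Choose $\beta$ diagonal such that $P$ is its stabilizer. Choose $\Lambda$ diagonal and traceless such that $e^{-2\pi\Lambda}$ acts by $\lambda_j$ on $F_j/F_{j-1}$. For $z\in e^{-2\pi\Lambda}U$ one has $F_j(z)\supset F_j(x)$. Equality for all $j$ is an open condition, and it holds exactly when $z$ has the Jordan type of $x$. So $\CC_0$ is open, and all its points have the same flag.\fin

From now on $(\Lambda,\beta)$ polarizes $\CC$. Let $\Sigma=S^1\times(0,\infty)$, with coordinates $(\theta,y)$ and measure $d\theta\,dy$, and let $\varrho=\min(y,1)$. Gauge transformations act on $\g$-valued $1$-forms by $g\cdot\A=g\A g^{-1}-dg\,g^{-1}$. We write $\A=A+\Psi$, with $A$ skew-Hermitian and $\Psi$ Hermitian, and $d_\A=d+[\A,\cdot]$. Define $\A_0$ by
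$$\A_0=\frac1y\Big(f\,d\theta-\frac h2\,dy\Big)\quad(y\leq1),\qquad\A_0=\Lambda\,d\theta+\beta\,dy\quad(y\geq2),$$
and by interpolating with a cut-off function of $y$ in between.

Fix $\delta\in(0,1)$ smaller than the positive eigenvalues of $\ad\beta$ and of the operator $|Q|$ of \eqref{Q}. For $1$-forms $b$ and functions $\nu$ with matrix values, set
$$\|b\|_H^2=\|b\|_2^2+\|\varrho\,\partial b\|_2^2,\qquad\|b\|_W=\|e^{\delta y}b\|_H,\qquad\|\nu\|_V=\|\varrho\,e^{\delta y}\nu\|_2,$$
where $\|\cdot\|_2$ is the $L^2$ norm. These define Hilbert spaces $H$, $W$ and $V$. Let $\E$ be the space of matrix-valued functions $w$ such that $w/y\in L^2$ and $(d_{A_0}w,[\Psi_0,w])\in W^2$, with the norm of this pair. A subscript $\g$ or $\k$ indicates the values.

By Lemma~\ref{prod}, $\E$ is a Banach $*$-algebra of bounded continuous functions tending to $0$ as $y\to0$, and it acts continuously on $W$ by multiplication. The elements of $1+\E$ with values in $G$, respectively $K$, therefore form Banach Lie groups $\G^\C$ and $\G$. Since $g\cdot\A=\A-(d_\A g)g^{-1}$, these groups act smoothly on
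$$\AA=\A_0+W_\g.$$

We give $\AA$ the weak metric $\langle b,c\rangle=\Re\int\tr(b_\theta c_\theta^*+b_yc_y^*)$ and the complex structures $I_1b=ib$ and $I_2(b_\theta,b_y)=(-b_y^*,b_\theta^*)$. Then $(\omega_2+i\omega_3)(b,c)=\int_\Sigma\tr(b\wedge c)$. Hitchin's equations are $\mu=0$, where $\mu=(\mu_1,\mu_2,\mu_3)$ has values in $\k^3$ and
$$\mu_1=i\sum_{s\in\{\theta,y\}}\big(\partial_s\Psi_s+[A_s,\Psi_s]\big),\qquad\mu_2+i\mu_3=\partial_\theta\A_y-\partial_y\A_\theta+[\A_\theta,\A_y].$$
One checks that $\mu(\A_0)=0$ for $y\leq1$ and for $y\geq2$. Hence $\mu:\AA\to V_\k^3$ is a continuous quadratic map.

Let $D_\A$ be the restriction of $d_\A$ to $\k$-valued functions, $D_\A^*$ its formal adjoint, and $\Delta_\A=D_\A^*D_\A$. Direct computation and the equivariance of $\mu$ give
\begin{equation}\label{mom}
d\mu_j(b)=-D_\A^*I_jb,\qquad D_\A^*I_jD_\A u=-[\mu_j(\A),u]\qquad(j=1,2,3).
\end{equation}
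With $I_0=1$, set $\D_\A b=(D_\A^*I_jb)_{0\leq j\leq3}$ and $\HH_\A=\{b\in W_\g~|~\D_\A b=0\}$.

\section{Hyperk\"ahler structure on the moduli space $\M$}\label{moduli}

This section deals with the quotient $\M=\mu^{-1}(0)/\G$. The reduction follows the scheme of \cite{HKLR} and \cite{Hit}. What has to be proved is that the weak metric of $\AA$ induces a strong and complete one.

\begin{thm}\label{hk}
The space $\M$ is a Hilbert manifold, with tangent space $\HH_\A$ at the class of $\A$. The $L^2$ metric and the $I_j$ define a strong hyperk\"ahler structure on $\M$, and each component of $\M$ is a complete metric space.
\end{thm}

We will need the following Lemma, here and in the next section.

\begin{lem}\label{gron}
Let $\A_t$, $0\leq t<t_1$, be a piecewise $C^1$ path in $\AA$ such that
$$\int_0^{t_1}\big(\|\dot\A_t\|_2+\|\D_{\A_t}\dot\A_t\|_V\big)\,dt<\infty.$$
Then $\A_t$ converges in $\AA$ as $t\to t_1$.
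\end{lem}

\pf{Lemma \ref{gron}}
Set $a=\A_t-\A_0$, where $\A_0$ denotes the background form. The norm $\|a\|_2$ is bounded. By \eqref{ellH}, $\|\dot a\|_H\leq\kappa(t)(1+\|a\|_H)$ with $\kappa$ integrable. By Gronwall's lemma, $\|a\|_H$ is bounded and $\|\dot a\|_H$ is integrable. Now \eqref{ellW} gives $\|\dot a\|_W\leq\kappa_1(t)(1+\|a\|_W)$ with $\kappa_1$ integrable. A second application of Gronwall's lemma shows that $\|\dot a\|_W$ is integrable.\fin

\pf{Theorem \ref{hk}}
Let $g\in\G$ and $\A'=g\cdot\A$. Then $d_Ag=(A-A')g$ and $[\Psi,g]=(\Psi-\Psi')g$. Moreover $g$ is unitary and $|dg|\leq|\A|+|\A'|$. Parts (iii) and (iv) of Lemma~\ref{prod} give
\begin{equation}\label{proper}
\|g-1\|_\E\leq C\|\A-\A'\|_W,
\end{equation}
with $C$ uniform for $\A$, $\A'$ in a bounded set. In particular the action is free.

Suppose that $\A_p\to\A$ and $g_p\cdot\A_p\to\A'$. By \eqref{proper} the $g_p$ are bounded, so $g_p\cdot\A\to\A'$. Applying \eqref{proper} to $g_pg_{p'}^{-1}$ shows that $(g_p)$ is a Cauchy sequence. Hence $\AA/\G$ is Hausdorff.

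By Lemma~\ref{lap}, $W_\g=D_\A\E_\k\oplus\ker D_\A^*$. So $(u,b)\mapsto e^u\cdot(\A+b)$ is a local diffeomorphism from $\E_\k\times\ker D_\A^*$ to $\AA$. By \eqref{proper}, a small ball of $\A+\ker D_\A^*$ meets each orbit at most once. Thus $\AA\to\AA/\G$ is a smooth principal bundle.

Now let $\mu(\A)=0$. By \eqref{mom}, $d\mu_j(I_lD_\A u)=\delta_{jl}\Delta_\A u$ for $1\leq j\leq 3$ and $0\leq l\leq3$. Lemma~\ref{lap} shows that $d\mu$ is onto, and that there is an $L^2$-orthogonal topological decomposition
\begin{equation}\label{split}
W_\g=\HH_\A\oplus\bigoplus_{j=0}^3I_jD_\A\E_\k,
\end{equation}
whose projections depend smoothly on $\A$. Hence $\M$ is a manifold with tangent space $\HH_\A$, and this space is stable under the $I_j$. On $\mu^{-1}(0)$ the constant forms $\omega_j$ are $\G$-invariant, and by \eqref{mom} they vanish on orbit directions. They descend to closed forms on $\M$. By Lemma~\ref{ell}, the norms $\|\cdot\|_2$ and $\|\cdot\|_W$ are equivalent on $\HH_\A$, so the metric is strong.

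A Cauchy sequence in a component of $\M$ has a subsequence lying on a piecewise $C^1$ path of finite length. The horizontal lift of this path satisfies $\D_{\A_t}\dot\A_t=0$. By Lemma~\ref{gron} it converges in the closed set $\mu^{-1}(0)$, and so the sequence converges in $\M$.\fin

\section{From flat connections to the moduli space $\M$}\label{flat}

The next Theorem is the counterpart, for our boundary conditions, of the existence and uniqueness of harmonic metrics (\cite{Cor}, \cite{Don1}, \cite{Sim}). No stability condition occurs. Note that the rotations of $S^1$ preserve $\A_0$, and therefore act isometrically on all our spaces.

\begin{thm}\label{kh}
The $\G^\C$-orbit of every flat $\A\in\AA$ meets $\mu^{-1}(0)$ in exactly one $\G$-orbit. There is a smooth rotation-equivariant map $\gamma$, from a neighborhood of the flat connections to $\G^\C$, such that $\mathcal{R}(\A):=\gamma(\A)\cdot\A$ lies in $\mu^{-1}(0)$ whenever $\A$ is flat.
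\end{thm}

\pf{Theorem \ref{kh}}
Set $\nu=\mu_1(\A)$ and consider the smooth differential equation
$$\dot\A_t=-I_1D_{\A_t}u_t,\qquad u_t=\Delta_{\A_t}^{-1}\nu,$$
with initial value $\A$. One has $\A_t=g_t\cdot\A$, where $\dot g_t=iu_tg_t$ and $g_0=1$. So $\A_t$ is flat if $\A$ is, and \eqref{mom} gives $\mu_1(\A_t)=(1-t)\nu$. Again by \eqref{mom},
$$\D_{\A_t}\dot\A_t=\big((1-t)[\nu,u_t],\,\nu,\,0,\,0\big).$$
By Lemma~\ref{lap}, $\|\dot\A_t\|_2$ and $\sup|u_t|$ are bounded independently of $t$. By Lemma~\ref{gron}, the solution exists on $[0,1]$. We set $\gamma(\A)=g_1$. Its smoothness and its equivariance follow from the same properties of the equation.

Suppose now that $\A$ and $g\cdot\A$ both lie in $\mu^{-1}(0)$. By the Leibniz rule and Lemma~\ref{prod}, an element of $\C\oplus\E$ with bounded pointwise inverse is invertible in $\C\oplus\E$. Functional calculus applied to $g^*g$ therefore gives $g=g'e^{iu}$ with $g'\in\G$ and $u\in\E_\k$. The function $t\mapsto\langle\mu_1(e^{itu}\cdot\A),u\rangle$ vanishes at $0$ and at $1$, and its derivative is $-\|D_{e^{itu}\cdot\A}u\|_2^2$. Hence $D_\A u=0$, and $u=0$.\fin

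\section{The hyperk\"ahler metric on the complex orbit $\OC$}\label{orbit}

It remains to recognize the orbit inside $\M$. The difficulty is that $I_2$ is a non-local operator, and that it must preserve smooth tangent vectors. We avoid boundary regularity theory for Hitchin's equations by using the rotations, which commute with the whole construction.

\begin{thm}\label{main}
Let $\CC$ be polarized by $(\Lambda,\beta)$. There is a smooth injective immersion $\iota:\OC\to\M$ whose tangent spaces are stable under $I_1$, $I_2$ and $I_3$. It induces on $\OC$ a hyperk\"ahler structure such that
$$I_1=i,\qquad\omega_2+i\omega_3=\Omega.$$
If $\CC$ is semi-simple and $\beta=0$, then $\iota(\OC)$ is dense in the complete strong hyperk\"ahler manifold $\M$, and $d\iota$ has dense range at every point.

In particular, every complex coadjoint orbit of the Virasoro algebra with non-zero central charge is hyperk\"ahler.
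\end{thm}

Let $W^\infty$ be the Fr\'echet space of all $b\in W_\g$ such that $\partial_\theta^pb\in W_\g$ for every $p$, and let $\AA^\infty=\A_0+W^\infty$. A \emph{framing} of $B\in\SS$ is a smooth map $\Gamma:\Sigma\to G$ such that
$$\Gamma=y^{h/2}\ \textrm{ for small }y,\qquad\Gamma=e^{-y\beta}k(\theta)\ \textrm{ for large }y,$$
where $k\in LG$ and $B_\infty:=k\cdot B\in\Lambda+L\uu$. We write $\Gamma\cdot B$ for the flat connection $\Gamma\cdot(B\,d\theta)$. Near the two ends, its difference with $\A_0$ equals respectively
$$\Ad(y^{h/2})(B-f)\,d\theta\qquad\textrm{and}\qquad\Ad(e^{-y\beta})(B_\infty-\Lambda)\,d\theta.$$
The first has non-negative weights and the second decays faster than $e^{-\delta y}$. Hence $\Gamma\cdot B\in\AA^\infty$.

\begin{prop}\label{nf}
(i) Every $B\in\OC$ has a framing, and the $\G^\C$-orbit of $\Gamma\cdot B$ does not depend on it.

(ii) If $\Gamma\cdot B$ and $\tilde\Gamma\cdot\tilde B$ are $\G^\C$-equivalent, then $B=\tilde B$.

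(iii) Every flat $\A\in\AA^\infty$ is $\G^\C$-equivalent to some $\Gamma\cdot B$ with $B\in\SS$. If $\A$ depends smoothly on finitely many parameters, then locally so do $B$ and $B_\infty$.
\end{prop}

\pf{Proposition \ref{nf}}
(i) The monodromies of the elements of $\Lambda+L\uu$ lie in $e^{-2\pi\Lambda}U$. They fill this set, as one sees by taking $\Phi=e^{-\theta\Lambda}n(\theta)$ with $n$ a path in $U$ constant near its ends. So $k$ exists by \eqref{floquet}, and $\Gamma$ exists because $LG$ is connected.

Given two framings, $g=\tilde\Gamma\Gamma^{-1}$ equals $1$ for small $y$. It equals $e^{-y\beta}p\,e^{y\beta}$ for large $y$, where $p\cdot B_\infty=\tilde B_\infty$. By Definition~\ref{pol} and \eqref{floquet}, $p\in LP$. The Levi component $\ell$ of $p$ commutes with $\beta$ and satisfies $\ell'+[\Lambda,\ell]=0$. The operator $\partial_\theta+\ad\Lambda$ is normal, so its skew-Hermitian and Hermitian parts both annihilate $\ell$. Thus $d_{A_0}\ell=[\Psi_0,\ell]=0$ for $y\geq2$. Since $g-\ell$ and its derivatives decay faster than $e^{-\delta y}$, we get $g\in\G^\C$.

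(ii) Let $g\in\G^\C$ send the first connection to the second. For small $y$, the map $n=y^{-h/2}g\,y^{h/2}$ is independent of $y$ and satisfies $n\cdot B=\tilde B$, so it is a smooth loop. Since $g\to1$ as $y\to0$, one has $n\in LN$. Lemma~\ref{ds}(ii) gives $B=\tilde B$.

(iii) Write $\A=\A_0+a$, and set $\Theta(u)=\ad u/(1-e^{-\ad u})$ for small $u$. If $e^u\cdot\A=\A_0+a'$, then
\begin{equation}\label{gauge}
d_{\A_0}u=\Theta(u)a-\Theta(-u)a',
\end{equation}
and conversely. We first make $a'_y$ vanish near $y=0$. For each $\theta$ this is the equation
$$\partial_yu-\tfrac1{2y}[h,u]=\Theta(u)a_y$$
on an interval $(0,\epsilon)$. On $\g_m$, the left-hand side has the right inverse
$$\psi\mapsto y^{m/2}\int_{y_m}^ys^{-m/2}\psi(s)\,ds,$$
where $y_m=0$ if $m\leq0$ and $y_m=\epsilon$ if $m\geq1$. By the Cauchy-Schwarz inequality, this function is bounded by $C\epsilon^{1/6}y^{1/3}\|\psi\|_{L^2}$.

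The functions $a(\theta,\cdot)$ and $y\partial_ya(\theta,\cdot)$ depend smoothly on $\theta$ in $L^2(0,1)$. In particular $|a|\leq Cy^{-1/2}$. For small $\epsilon$, the contraction principle gives a solution $u$, smooth in $\theta$, with $u$ and $\partial_\theta u$ of order $O(y^{1/3})$. By flatness, the new $\theta$-component is $\Ad(y^{h/2})B_1$ for some $B_1\in L\g$. It differs from $f/y$ by $O(y^{-2/3})$, so $B_1\in f+L\g_{\geq-1}$.

Write $B_1=n\cdot B$ as in Lemma~\ref{ds}(ii), and compose $e^u$ with $y^{h/2}n^{-1}y^{-h/2}$. Decreasing $\epsilon$, we obtain a new $u$, with $\partial_\theta u$ bounded and $u\to0$ as $y\to0$, such that $e^u\cdot\A=y^{h/2}\cdot B$.

Let us check that $u$ agrees near $y=0$ with an element of $\E$. The right-hand side of \eqref{gauge} is in $L^2$. For $m\neq1$, the $y$-component of \eqref{gauge} and Hardy's inequality give $u_m/y\in L^2$. Indeed the homogeneous solution $y^{m/2}$ satisfies this for $m\geq2$, and is excluded by $u\to0$ for $m\leq0$. The $\theta$-component gives $[f,u]/y\in L^2$, hence also $u_1/y\in L^2$. Then $du\in L^2$ by \eqref{gauge}. Differentiating \eqref{gauge}, and using that $ya$ and $ya'$ are bounded, we get $y\,\partial^2u\in L^2$. This proves the claim.

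At the other end we solve $\partial_yu+[\beta,u]=\Theta(u)a_y$ on $(R,\infty)$. We integrate from $\infty$ on the non-positive eigenspaces of $\ad\beta$, and from $R$ on the others. This right inverse is bounded from $e^{-\delta y}L^2$ to $e^{-\delta y}H^1$, uniformly in $R$. For large $R$, the contraction principle gives a solution in $e^{-\delta y}H^2$, smooth in $\theta$. The new $\theta$-component is $\Ad(e^{-y\beta})B_\infty$, and its decay forces $B_\infty\in\Lambda+L\uu$.

Cutting off the two functions $u$, we obtain a $\G^\C$-equivalent connection $\A'$ which has the required form at both ends. Solve $\partial_y\Gamma'=-\A'_y\Gamma'$ with $\Gamma'=y^{h/2}$ for small $y$. By flatness $\A'=\Gamma'\cdot B$. For large $y$ one has $\Gamma'=e^{-y\beta}k$ with $k\cdot B=B_\infty$. A smooth $\Gamma$ with the same ends differs from $\Gamma'$ by an element of $\G^\C$. Finally, parameters enter the two contraction arguments in the same way as $\theta$.\fin

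\pf{Theorem \ref{main}}
Let $\iota(B)$ be the class of $\mathcal{R}(\Gamma\cdot B)$. By Theorem~\ref{kh} and Proposition~\ref{nf}, $\iota$ is well defined and injective.

Near a point $B_0$ of $\OC$, keep $B_\infty$ fixed. A local holomorphic section of $G\to\CC$ and formula \eqref{floquet} give $k=k_B$ depending holomorphically on $B$. Take
$$\Gamma_B=\Gamma_{B_0}\exp\big(\chi(y)\log(k_{B_0}^{-1}k_B)\big),$$
where $\chi=0$ for small $y$ and $\chi=1$ for large $y$. Then $\A_B=\Gamma_B\cdot B$ is a holomorphic function of $B$ with values in $\AA^\infty$. So $\iota$ is smooth.

By \eqref{split}, the tangent space of $\M$ is the kernel of the linearized curvature modulo $d_\A\E_\g$. This description is $I_1$-linear. It is also $\G^\C$-invariant, as is the form $\int\tr(b\wedge c)$. We may therefore compute $d\iota$ and $\iota^*(\omega_2+i\omega_3)$ at $\A_B$. In particular $d\iota$ is complex linear.

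For a tangent vector $\dot B$, set $\xi=k^{-1}\dot k$, so that $\dot B=\nabla_B\xi$. Then $\dot\A_B=d_{\A_B}\tilde\xi$, where $\tilde\xi=\Ad(y^{h/2})\xi$ for small $y$ and $\tilde\xi=0$ for large $y$. For small $y$, $\dot\A_B$ has no $dy$ component. Stokes' formula gives, for small $\epsilon$,
$$\int_\Sigma\tr(d_{\A_B}\tilde\xi\wedge d_{\A_B}\tilde\eta)=\int_{y=\epsilon}\tr(\tilde\xi\,d_{\A_B}\tilde\eta)=\int_{S^1}\tr(\xi\,\nabla_B\eta)\,d\theta.$$
Hence $\iota^*(\omega_2+i\omega_3)=\Omega$.

If $d\iota(\dot B)=0$, then $\dot\A_B=d_{\A_B}v$ with $v\in\E_\g$. For small $y$ this means that $v=\Ad(y^{h/2})\zeta$ with $\nabla_B\zeta=\dot B$. Since $v\to0$, one has $\zeta\in L\g_{>0}$, and $\dot B=0$ by Lemma~\ref{ds}(i). So $d\iota$ is injective.

Let us determine its range. Denote by $r_\alpha$ the rotation of angle $\alpha$. A family $b_s$ is smooth in $W^\infty$ if and only if $(s,\alpha)\mapsto r_\alpha b_s$ is smooth in $W$ near $\alpha=0$. Consequently, \emph{a smooth map commuting with small rotations preserves smooth families in $W^\infty$.} This applies to $\mathcal{R}$ and to the projections of \eqref{split}. Thus $\A=\mathcal{R}(\A_B)$ lies in $\AA^\infty$, and the range of $d\iota$ is contained in $\HH_\A\cap W^\infty$.

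For $\A'$ close to any point of $\mu^{-1}(0)$, the implicit function theorem gives unique small $u_1,u_2,u_3\in\E_\k$ such that
$$\Pi(\A'):=\A'+\sum_{j=1}^3I_jD_{\A'}u_j\in\mu^{-1}(0).$$
This local retraction is smooth, and by uniqueness it commutes with small rotations. For $b\in\HH_\A\cap W^\infty$, the curve $\Pi(\A+sb)$ is therefore smooth in $\AA^\infty$. It consists of flat connections and is tangent to $b$. Proposition~\ref{nf} gives smooth curves $B_s$ and $B_{\infty,s}$, with $B_s=B$ at $s=0$. Since $\CC_0$ is open in $e^{-2\pi\Lambda}U$, one has $B_s\in\OC$ for small $s$, and $\iota(B_s)$ is the class of $\Pi(\A+sb)$. So the range of $d\iota$ is exactly $\HH_\A\cap W^\infty$, which is stable under the $I_j$.

The same argument with one more parameter shows that the induced endomorphisms $I_j$ of $T\OC$ take smooth curves to smooth curves. On a Fr\'echet manifold, this means that they are smooth \cite{KM}. The metric and the closed forms $\omega_j$ are pulled back from $\M$, so $\OC$ is hyperk\"ahler.

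Suppose finally that $\beta=0$. Then $B_\infty=\Lambda$, so every point of $\mu^{-1}(0)\cap\AA^\infty$ represents a point of $\iota(\OC)$. Any point of $\mu^{-1}(0)$ is a limit of such points: regularize by convolution in $\theta$, then apply $\Pi$. In the same way, convolution followed by projection shows that $\HH_\A\cap W^\infty$ is dense in $\HH_\A$. The assertion on the Virasoro algebra follows from \eqref{vir} and Lemma~\ref{all}.\fin

\section{Restriction to the real orbit $\mathcal{O}$}\label{restr}

We now compare our metrics with the classical K\"ahler geometry of the real orbits (\cite{PS}, \cite{Kir}). Let $K_f$ be the centralizer of $(e,h,f)$ in $K$, so that $K_f=K$ when $f=0$.

\begin{thm}\label{real}
The hyperk\"ahler structure of $\OC$ is invariant under rotations and under $LK_f$. In the two following cases, with $\beta=0$, the real locus $\mathcal{O}\subset\OC$ is an $I_2$-complex submanifold whose K\"ahler form is the real KKS form.

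(a) $f=0$, $\Lambda\in\k$ and $\mathcal{O}=LK\cdot\Lambda$. The induced metric is the invariant one given at $\Lambda$ by
$$\|\nabla_\Lambda\xi\|^2=\big\langle\xi,|\partial_\theta+\ad\Lambda|\,\xi\big\rangle_{L^2(S^1)}.$$

(b) $G=\SL_2(\C)$ with the standard triple, $\Lambda$ is real, and $\mathcal{O}$ is the set of real potentials $q$ in $\OC$. At a constant $q\in\mathcal{O}$, and for $v=\sum v_pe^{ip\theta}$,
\begin{equation}\label{wp}
\|\delta_vq\|^2=\pi\sum_{p\in\mathbb{Z}}\big|p\,(p^2+4q)\big|\,|v_p|^2.
\end{equation}
\end{thm}

\pf{Theorem \ref{real}}
Extend a loop of $K_f$ to a smooth map $\Sigma\to K$ which is independent of $y$ for small $y$ and equal to $1$ for large $y$. This map acts on $\AA$. It preserves the flat hyperk\"ahler structure and $\mu^{-1}(0)$, normalizes $\G$ and $\G^\C$, and takes framed connections to framed connections. The same is true of rotations. Theorem~\ref{kh} then shows that $\iota$ is equivariant, which proves the invariance.

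Let $\varsigma(x)=-x^*$ in case (a) and $\varsigma(x)=\bar x$ in case (b). This involution fixes $\A_0$ and preserves $\mu^{-1}(0)$, so it acts on $\M$, compatibly with $\iota$. It is an isometry which commutes with $I_2$ and anticommutes with $I_1$. Its fixed locus in $\OC$ is $\mathcal{O}$. Hence $\mathcal{O}$ is $I_2$-complex, with K\"ahler form $\omega_2=\Re\,\Omega$.

At the points considered, $I_2$ commutes with the generator $T$ of a one-parameter group of symmetries. Here $T=\partial_\theta+\ad\Lambda$ in case (a) and $T=\partial_\theta$ in case (b). So $I_2$ preserves the eigenspaces of $T^2$ in $T\mathcal{O}$. These are finite-dimensional and mutually orthogonal.

On each eigenspace, \eqref{kks} or \eqref{vir} gives $\omega_2=c\,(J\cdot,\cdot)$. Here $J=T/|T|$, $c$ is a non-zero constant, and $(\cdot,\cdot)$ is the $L^2$ product of the $\xi$'s or of the $v$'s. The operator $-cJI_2$ is symmetric and positive, with square $c^2$. It therefore equals $|c|$, and the metric is $|c|\,(\cdot,\cdot)$. One has $|c|=|T|$ in case (a) and $|c|=\frac12|p(p^2+4q)|$ in case (b). This gives the formulas for real vectors. They extend to complex vectors because $\varsigma$ and $I_1$ are isometries.\fin

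\begin{rem}{\rm
Every constant real $q\neq0$ falls under case (b), with $\Lambda$ symmetric if $q>0$ and skew-symmetric if $q<0$. For $q=-1/4$ the monodromy is $-1$, and the real orbit of $q$ is $\mathrm{Diff}(S^1)/\mathrm{PSL}_2(\R)$. Formula \eqref{wp} becomes $\pi\sum|p^3-p|\,|v_p|^2$, which is the Weil-Petersson metric. The tangent space of $\M$ at this point is thus the complexification of the tangent space of the Hilbert manifold of \cite{TT}. We do not claim that the induced metric equals the Weil-Petersson metric at the other points of the real orbit. The two have the same K\"ahler form.}
\end{rem}

\appendix
\section{Estimates on the half-cylinder}

Cover $\Sigma$ by squares of side comparable to $\varrho$, whose doubles have bounded overlap. The norms of section~\ref{prel} are chosen so that local estimates on the unit square can be rescaled and summed. The form $\varrho\A_0$ is bounded.

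We also use compactly supported cut-off functions $\chi_p(y)$ tending to $1$, with $|d\chi_p|\leq C/y$. They justify the integrations by parts involving a function $u$ with $u/y\in L^2$. We set $\|b\|_4=\|\varrho^{1/2}b\|_{L^4}$ and $\A=\A_0+a\in\AA$.

\begin{lem}\label{prod}
(i) One has $\|b\|_4^2\leq C\|b\|_2\|b\|_H$ and $\|\,|b||c|\,\|_V\leq C\|b\|_W\|c\|_H$.

(ii) Let $v$ be a real function with $v/y\in L^2$ and $|dv|\leq|c|$. Then $\|v/y\|_2\leq2\|c\|_2$. If $c\in W$, then $\sup|v|\leq C\|c\|_W$, and $v\to0$ uniformly as $y\to0$.

(iii) If $w$ is bounded and $|dw|\leq\kappa/\varrho+|c|$, then left and right multiplication by $w$ on $W$ have norm at most $C(\sup|w|+\kappa+\|c\|_4)$.

(iv) If $w/y\in L^2$ and $c=(d_Aw,[\Psi,w])\in W^2$, then $w\in\E$ and $\sup|w|+\|w\|_\E\leq C\|c\|_W$, where $C$ depends only on a bound for $\|a\|_W$.
\end{lem}

\pf{Lemma \ref{prod}}
The first inequality in (i) is Ladyzhenskaya's inequality, summed over the squares. The second follows from it by H\"older's inequality.

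The first assertion of (ii) is Hardy's inequality. On each square, Morrey's inequality bounds the oscillation of $v$ by the local contribution to $\|c\|_4$. For $y\leq2$, the mean of $|v|$ on a square is bounded by the local contribution to $\|v/y\|_2$. For $y\geq2$, the oscillations decay like $e^{-\delta y}$ and can be summed. This proves (ii).

Part (iii) follows from the Leibniz rule and (i). For (iv), Kato's inequality $|d|w||\leq|d_Aw|$ and (ii) bound $\sup|w|$. Then $|dw|\leq|c|+C(\varrho^{-1}+|a|)\sup|w|$. By (iii), the commutators of $w$ with the two parts of $a$ are bounded in $W$.\fin

Up to a constant isomorphism, $\D_\A b$ is the pair
$$\sum_{s\in\{\theta,y\}}\big(\partial_sb_s-[\A_s^*,b_s]\big),\qquad\partial_\theta b_y-\partial_yb_\theta+[\A_\theta,b_y]-[\A_y,b_\theta].$$
This operator is elliptic. For $\A=\A_0$ and $y\geq2$, it is equivalent to $\partial_y+Q$ acting on $(b_\theta,b_y)$, where
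\begin{equation}\label{Q}
Q=\begin{pmatrix}\ad\beta&-T\\-T^*&-\ad\beta\end{pmatrix},\qquad T=\partial_\theta+\ad\Lambda.
\end{equation}
The operator $Q$ is self-adjoint on $L^2(S^1,\g^2)$ and has discrete spectrum.

\begin{lem}\label{ell}
If $b\in L^2\cap H^1_{loc}$ and $\D_\A b\in V$, then $b\in W$ and
\begin{align}
\|b\|_H&\leq C\big(\|\D_\A b\|_V+(1+\|a\|_2\|a\|_H)\|b\|_2\big),\label{ellH}\\
\|b\|_W&\leq C\big(\|\D_\A b\|_V+(1+\|a\|_W)\|b\|_H\big),\label{ellW}
\end{align}
with $C$ independent of $\A$.
\end{lem}

\pf{Lemma \ref{ell}}
Summing the interior estimates gives
\begin{equation}\label{int}
\|b\|_H\leq C\big(\|\varrho\,\D_{\A_0}b\|_2+\|b\|_2\big).
\end{equation}
The difference $\D_\A b-\D_{\A_0}b$ is bounded pointwise by $C|a||b|$. By Lemma~\ref{prod}(i), for every $\epsilon>0$,
$$\|\varrho\,|a||b|\|_2\leq\|a\|_4\|b\|_4\leq\epsilon\|b\|_H+C_\epsilon\|a\|_2\|a\|_H\|b\|_2.$$
This proves \eqref{ellH} for $\chi_pb$, and then for $b$ in the limit. It follows that
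$$\|\D_{\A_0}b\|_V\leq\|\D_\A b\|_V+C\|a\|_W\|b\|_H.$$

Cut $b$ off so that it is supported in $y>2$, and expand it in eigenfunctions of $Q$. Each coefficient is an $L^2$ solution of $\phi'+\lambda\phi=\psi$, where $\lambda>\delta$ or $\lambda\leq0$. It is obtained by integrating from $2$ in the first case and from $\infty$ in the second. Young's inequality gives
$$\|e^{\delta y}\phi\|_2\leq|\lambda-\delta|^{-1}\|e^{\delta y}\psi\|_2.$$
Thus $\|e^{\delta y}b\|_2$ is bounded by the right-hand side of \eqref{ellW}. Applying \eqref{int} to $e^{\delta y}b$ completes the proof.\fin

\begin{lem}\label{lap}
For every $\A\in\AA$, the operator $\Delta_\A:\E_\k\to V_\k$ is an isomorphism. If $\Delta_\A u=\nu$, then
$$\|D_\A u\|_2+\sup|u|\leq C\|\nu\|_V,$$
with $C$ independent of $\A$.
\end{lem}

\pf{Lemma \ref{lap}}
For $\k$-valued $u$, one has $|D_\A u|^2=|d_Au|^2+|[\Psi,u]|^2\geq|d|u||^2$. So $\|u/y\|_2\leq2\|D_\A u\|_2$ whenever $u/y\in L^2$. This gives injectivity.

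Since $\|y\nu\|_2\leq C\|\nu\|_V$, the Riesz theorem provides a weak solution $u$ with $u/y\in L^2$ and $\|D_\A u\|_2\leq C\|\nu\|_V$. The coefficients lie in $H^1_{loc}$, hence in every $L^s_{loc}$ with $s<\infty$. Elliptic regularity gives first $u\in W^{2,s}_{loc}$ for $s<2$, and then $u\in H^2_{loc}$.

In the same way, let $v$ solve the scalar equation $d^*dv=|\nu|$ with $v/y$ and $dv$ in $L^2$. The proof of Lemma~\ref{ell} applies to $d+d^*$, since $\delta<1$, and gives $\|dv\|_W\leq C\|\nu\|_V$. By Lemma~\ref{prod}(ii), $\sup|v|\leq C\|\nu\|_V$. Kato's inequality gives $d^*d|u|\leq|\nu|$ in the weak sense. Testing against $(|u|-v)_+$ yields $|u|\leq v$, which is the required bound.

Finally, by \eqref{mom}, the components of $\D_\A D_\A u$ are $\nu$ and the $-[\mu_j(\A),u]$, and these lie in $V$. So $D_\A u\in W$ by Lemma~\ref{ell}, and $u\in\E_\k$ by Lemma~\ref{prod}(iv). The bounded operator $\Delta_\A$ is bijective, hence an isomorphism.\fin

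\end{document}
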